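\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\br}{\mathbf r}
\newcommand{\sym}[1]{\langle #1\rangle}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Ehr}{Ehr}
\DeclareMathOperator{\Pyr}{Pyr}

\begin{document}

\title[Equidecomposability of rational polytopes]{Resolutions by covers and
equidecomposability of rational polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

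\begin{abstract}
We prove that, in every dimension, lattice polytopes with the same Ehrhart
polynomial are unimodularly equidecomposable. For rational polytopes we give a
complete invariant, which is read off from a resolution of the algebra of
polytopes. We also disprove a conjecture of Haase and McAllister on period
collapse, and show that it becomes true after passing to iterated pyramids.
\end{abstract}

\maketitle
\setlength{\parindent}{0pt} \setlength{\parskip}{0.3cm}

\section{Introduction}

The subject of this paper is Hilbert's third problem for the group
$\Gamma=\Z^d\rtimes GL_d(\Z)$. Two polytopes in $\R^d$ are equidecomposable if
one of them can be partitioned into finitely many relatively open rational
simplices which, after each has been moved by an element of $\Gamma$, partition
the other. Equidecomposable polytopes have the same Ehrhart function
$L_P(n)=|nP\cap\Z^d|$. The question of the converse goes back to Kantor \cite{Ka}
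and to Haase and McAllister \cite{HM}. For lattice polytopes the converse holds
in the plane \cite{Gr}, and Erbe, Haase and Santos proved it in dimension three
\cite{EHS}. In arbitrary dimension it is known after dilating both polytopes
\cite{HM}, or after adding the same extra pieces to both \cite{BK}. As far as we
know, the question itself has remained open in all dimensions $d\geq4$. For
rational polygons the converse fails, as Turner and Wu showed \cite{TW}. Haase
and McAllister also asked for an analogue of the Dehn invariant. They
conjectured that a rational polytope whose Ehrhart function is a polynomial is
equidecomposable with a disjoint union of relatively open lattice simplices.

Our first step resembles a construction of Li and Norling \cite{LN}, developed further in
\cite{LM}. Suppose that a group acts on a commutative $\Z$-algebra generated by
idempotents, and that the natural generators satisfy linear relations. Li and
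Norling record these relations by an invariant system of finite covers. This
leads to a resolution by permutation modules, from which homology is computed
in terms of orbits. We use their language of covers for the algebra spanned by the
characteristic functions of rational polytopes. The generators are regular
simplices, and there is one cover for each edge of a regular simplex. We need
only the first two terms of a resolution, and only their module structure.
They give a presentation of the coinvariants by symbols which list the
denominators of the vertices.

Equality in the coinvariants means equidecomposability after adding extra
pieces, and these have to be removed. For Euclidean motions this is Zylev's
theorem \cite{Zy}, whose proof moves small pieces to wherever there is room.
That is impossible for $\Gamma$, which has discrete orbits and contains no small
translations. General comparison theorems such as \cite{GL} do not apply
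either, since $\Gamma$ is not amenable. We imitate translations by shears, which
works away from finitely many rational hyperplanes. An induction on dimension
reduces the exceptional set to neighbourhoods of rational points, and these can
be compressed by congruence subgroups.

The outcome is that the class of a rational polytope in an explicitly presented
abelian group is a complete invariant (Theorem~\ref{main}). We do not determine
the structure of this group in general, but we can evaluate the invariant in two
situations. First, lattice polytopes of any dimension are equidecomposable if
and only if they have the same Ehrhart polynomial (Theorem~\ref{lattice}).
Secondly, rational polytopes have the same Ehrhart function if and only if
sufficiently high iterated pyramids over them are equidecomposable, and the
conjecture of Haase and McAllister holds for such pyramids
(Theorem~\ref{pyramid}).

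The conjecture itself is false. In \S~\ref{examples} we give a triangle which
violates it for rational pieces; the obstruction is a modular symbol of level
$11$. We then construct a three-dimensional polytope which violates it even if
pieces with irrational vertices are allowed.

\section{A resolution of the algebra of rational polytopes}

Throughout, $d\geq2$. We write $h$ for the last coordinate on $\Z^{d+1}$ and call
it the height. Then $\Gamma$ is the group of automorphisms of $\Z^{d+1}$ which
preserve $h$. The denominator $\den v$ of $v\in\Q^d$ is the least positive
integer $a$ with $av\in\Z^d$, and we put $\tilde v=(av,a)$. For a rational
polytope or affine subspace $F$, let $M_F$ be the lattice of integer vectors in
the linear span of $F\times\{1\}$. The denominator of an affine subspace $F$ is
the positive generator of $h(M_F)$.

A simplex $\sigma$ with vertices $v_i$ is \emph{regular} if the $\tilde v_i$ form
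a basis of $M_\sigma$. A regular lattice simplex is called \emph{unimodular}. A
triangulation is regular if all its simplices are. An open simplex always means
a relatively open one.

\begin{definition}
A \emph{polyhedral set} is a finite union of open rational simplices. For
polyhedral sets we write $X\sim Y$ if they are equidecomposable. Given a finite
set $\cN$ of positive integers, a polyhedral set is \emph{admissible} if its
closure contains no point with denominator in $\cN$. Let $D(\cN)$ be the
$\Z$-algebra spanned by the functions $1_X$ with $X$ admissible. Let $K_d(\cN)$
be its group of $\Gamma$-coinvariants, and let $[X]$ be the class of $1_X$. We
put $K_d=K_d(\varnothing)$.
\end{definition}

We use two facts about regular triangulations. The stellar subdivision at a
face $\tau$ introduces the vertex corresponding to $\sum_{v\in\tau}\tilde v$.
\begin{itemize}
\item[(T1)] A finite union of rational polytopes has a regular triangulation in
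which each of them is a subcomplex \cite[\S~2.6]{Fu}.
\item[(T2)] Two regular fans with the same support, and in particular two
regular triangulations of a polytope, are joined by a sequence of stellar
subdivisions and their inverses \cite{Mo,Wl,AMR}.
\end{itemize}
In (T2), subdivisions at edges suffice. Indeed, let $\tau$ have at least three
vertices, and let $p$ be the vertex introduced by subdividing an edge $v_0v_1$ of
$\tau$. Subdividing at $\tau$ and then at $v_0v_1$ has the same result as
subdividing at $v_0v_1$ and then at the smaller simplex
$\{p\}\cup\tau\setminus\{v_0,v_1\}$. Now use induction.

The admissible polytopes, together with $\varnothing$, form a semilattice which
generates $D(\cN)$. It is not independent, and by \cite[Lemma~3.1]{LN} all
relations come from finite covers. The following small system of covers is
enough. Let $\Sigma_0$ be the set of admissible open regular simplices, and let
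$\Sigma_1$ be the set of pairs $(\sigma,e)$ with $\sigma\in\Sigma_0$ and $e$ an
edge of $\sigma$. Subdivision at $e$ cuts $\sigma$ into two open halves
$\sigma',\sigma''$ and an open wall $\tau$. We put
$\partial(\sigma,e)=\sigma-\sigma'-\sigma''-\tau$.

\begin{proposition}\label{resolution}
The sequence of $\Z\Gamma$-modules
\[
\Z[\Sigma_1]\xrightarrow{\ \partial\ }\Z[\Sigma_0]\longrightarrow D(\cN)
\longrightarrow0
\]
is exact, where the second map sends $\sigma$ to $1_\sigma$.
\end{proposition}

\begin{proof}
The composite is zero, and the second map is onto by (T1). Let $\sigma\in\Sigma_0$
and let $\cT$ be a regular triangulation of its closure. Consider the sum of the
open simplices of $\cT$ which lie in $\sigma$. Modulo the image of $\partial$,
this sum does not change under subdivision at an edge. By (T2) it is therefore
congruent to $\sigma$.

Now suppose that $\sum n_\sigma1_\sigma=0$. Choose one triangulation as in (T1)
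for the closures of all the $\sigma$ involved. Then $\sum n_\sigma\sigma$ is
congruent to a combination of open simplices of this triangulation. These are
disjoint, so all coefficients vanish.
\end{proof}

It remains to describe the orbits; compare \cite{CM}. Let $\sigma$ be a regular
$k$-simplex whose vertices have denominators $a_0,\dots,a_k$, and let $g$ be
their greatest common divisor. If $k=d$, then $g=1$. If $k=d-1$, a generator of
$\Z^{d+1}/M_\sigma$ has a height $c\in(\Z/g)^\times/\pm1$, which we call the
\emph{label} of $\sigma$.

\begin{lemma}\label{orbits}
The $\Gamma$-orbit of a regular $k$-simplex with ordered vertices is determined by
$(a_0,\dots,a_k)$, together with the label if $k=d-1$. All such data occur,
subject to $g=1$ if $k=d$.
\end{lemma}

\begin{proof}
Complete $\tilde v_0,\dots,\tilde v_k$ to a basis of $\Z^{d+1}$. The heights of
the $d-k$ new vectors generate $\Z/g$. They can be changed by multiples of $g$
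and by $GL_{d-k}(\Z)$. If $d-k\geq2$, they can thus be brought to
$(1,0,\dots,0)$. If $d-k=1$, only the label remains. Two bases with the same
heights differ by an element of $\Gamma$. Finally, every tuple of $d+1$ coprime
integers is the tuple of heights of some basis.
\end{proof}

In particular, points with the same denominator lie in the same orbit. The
denominators occurring in the closure of $\sigma$ are the numbers $\sum m_ia_i$
with coprime $m_i\geq0$, so admissibility can be read off from the $a_i$. Taking
coinvariants in Proposition~\ref{resolution}, we obtain

\begin{corollary}\label{symbols}
$K_d(\cN)$ is generated by the admissible symbols $\sym{a_0,\dots,a_k}$ with
$0\leq k\leq d$. They are symmetric in their entries, have coprime entries if
$k=d$, and carry a label if $k=d-1$. The defining relations are
\[
\sym{a,b,\br}=\sym{a+b,b,\br}+\sym{a,a+b,\br}+\sym{a+b,\br}
\]
for admissible $\sym{a,b,\br}$. For $k=d-1$ the first three symbols have the
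same label. For $k=d$ the last symbol has label $\pm a$.
\end{corollary}

Similar relations, with entries in a finite group, define the symbol groups of
Kontsevich, Pestun and Tschinkel \cite{KPT}.

\section{Existence of equidecompositions}

We keep $\cN$ fixed. Our aim is to show that $[X]=[Y]$ implies $X\sim Y$ whenever
$X$ and $Y$ are large enough in the following sense.

\begin{definition}
A polyhedral set is \emph{full} if, for every $N\notin\cN$, the closure of its
interior contains a point of denominator $N$.
\end{definition}

We work modulo finite sets until the last moment. Write $X\approx Y$ if $X$ and
$Y$ become equidecomposable after finite subsets are removed. Write
$X\preceq Y$ if $X\approx Y'$ for some polyhedral set $Y'\subseteq Y$. Both
relations are transitive and compatible with disjoint unions. Volume and
fullness are invariant under $\approx$, and admissibility is invariant under
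$\sim$. All intervals and boxes below are rational, and boxes are parallel to
the axes.

In the first step we collect three ways of making room. In the second step we
show that sets can be compared by volume. In the third step we deduce
cancellation.

\paragraph{\it First step}

\begin{lemma}\label{split}
{\rm(i)} A non-empty open set contains points of every sufficiently large
denominator.

{\rm(ii)} Full sets $Y_1,\dots,Y_m$, not necessarily distinct, contain pairwise
disjoint full subsets $Y_i'\subseteq Y_i$ of arbitrarily small volume.
\end{lemma}

\begin{proof}
(i) Let $N$ have $\nu$ distinct prime factors. By inclusion and exclusion, an
interval of length $\varepsilon N$ contains at least
$\varepsilon\varphi(N)-2^\nu$ integers prime to $N$. This is positive for large
$N$. Apply it to the first coordinate.

(ii) Choose small disjoint open boxes $B_i\subseteq Y_i$, and choose $N_0$ such
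that each $B_i$ contains points of all denominators $N>N_0$. For each $i$ and
each $N\leq N_0$ outside $\cN$, choose an open $d$-simplex in $Y_i$ with a vertex
of denominator $N$. We can take these simplices thin enough to be disjoint, and
we can shrink them towards those vertices.

Let $B_i'$ be $B_i$ with the closures of all these simplices removed. Once the
simplices are small enough, $B_i'$ still contains points of all denominators
$N>N_0$. For it contains a fixed box, which by (i) takes care of all but finitely
many $N$, and for the remaining $N$ we fix a point of $B_i$ in advance. Let
$Y_i'$ be the union of $B_i'$ and the simplices chosen in $Y_i$.
\end{proof}

\begin{lemma}\label{cones}
Let $C\subseteq\R^d$ be a closed pointed polyhedral cone, $O$ a non-empty open
cone, and $N\geq1$. There is $g\in SL_d(\Z)$ with $g\equiv1\bmod N$ and
$g(C\setminus\{0\})\subseteq O$.
\end{lemma}

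\begin{proof}
Let $v$ be an integer vector with $\pm v\notin C$. There is an integral linear
form $\phi$ which vanishes at $v$ and is positive on $C\setminus\{0\}$. For large
$n$, the map $x\mapsto x+nN\phi(x)v$ sends $C\setminus\{0\}$ into any given open
cone around $v$. Now fix an integer vector $v\in O$. Since $d\geq2$, there is an
integer vector $v'\notin C\cup-C$ which is not parallel to $v$. Push $C$ first
towards $v'$ and then towards $v$.
\end{proof}

For $\eta>0$, let $\Q_\eta$ be the discrete set of rationals with denominator at
most $1/\eta$.

\begin{lemma}\label{shear}
Let $I,I'$ be compact intervals with $|I'|\geq|I|+\eta$, and let $i\neq j$.
Suppose that $X$ is polyhedral, that $x_i\in I$ on $X$, and that
$x_j\notin\Q_\eta$ on the closure of $X$. Then there is an equidecomposition,
changing only the coordinate $x_i$, from $X$ to a set on which $x_i\in I'$.
\end{lemma}

\begin{proof}
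If $t\notin\Q_\eta$, then $\Z+\Z t$ meets every open interval of length $\eta$.
So there are integers $k,n$ such that $I+k+nt$ lies in the interior of $I'$. This
is an open condition on $t$. By compactness, the range of $x_j$ on $X$ is covered
by finitely many disjoint intervals, on each of which one pair $(k,n)$ works.
Over such an interval, apply the element $x_i\mapsto x_i+k+nx_j$ of $\Gamma$. The
resulting map is injective because it preserves $x_j$.
\end{proof}

\paragraph{\it Second step}

\begin{lemma}\label{thin}
Let $X$ be admissible, $Y$ full, and $Z$ a finite union of compact boxes of
dimension less than $d$. Then $X\cap U\preceq Y$ for some polyhedral
neighbourhood $U$ of $Z$.
\end{lemma}

\begin{proof}
We use induction on the dimension $k$ of $Z$. By Lemma~\ref{split} we may assume
that $Z$ is a single box.

Let $Z=\{z\}$. We may assume that $z$ lies in the closure of $X$, so that
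$N=\den z\notin\cN$. After moving $Y$ by an element of $\Gamma$, the point $z$
lies in the closure of the interior of $Y$. Hence, near $z$, the set $Y$ contains
$z+O$ for some non-empty open cone $O$. Choose $2^d$ disjoint open subcones of
$O$. By Lemma~\ref{cones}, each orthant is mapped into one of them by some
$g\equiv1\bmod N$, and $x\mapsto z+g(x-z)$ belongs to $\Gamma$. Thus
$U\preceq Y$ for every sufficiently small cube $U$ around $z$.

Let $k\geq1$. We may assume that $x_d$ is constant on $Z$ and that $x_1$ is not.
Take disjoint full subsets $Y',Y''$ of $Y$, and a cube
$J_1\times\dots\times J_d\subseteq Y'$ of side $2\eta$. Cover a neighbourhood of
the projection of $Z$ to $\R^{d-1}$ by cubes $B_1,\dots,B_m$ of side $\eta$.
Choose disjoint compact intervals
\[
J_{d,1},\dots,J_{d,m}\subseteq J_d\setminus\Q_\eta
\]
of a common length $2\eta'$. Let $I$ be the interval of length $\eta'$ centred at
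the value of $x_d$ on $Z$.

The set $Z\cap\{x_1\in\Q_{\eta'}\}$ is a finite union of boxes of dimension
$k-1$. By induction it has a neighbourhood $U'$ with $X\cap U'\preceq Y''$.
Choose a neighbourhood $U\subseteq\bigcup_rB_r\times I$ of $Z$ so small that
$x_1\notin\Q_{\eta'}$ on the closure of $U\setminus U'$. Partition
$(X\cap U)\setminus U'$ into sets $X_r\subseteq B_r\times I$. Lemma~\ref{shear}
with $j=1$ moves the last coordinate of $X_r$ into $J_{d,r}$. After that,
Lemma~\ref{shear} with $j=d$ moves each $x_i$, $i<d$, into $J_i$. The images of
the $X_r$ are disjoint subsets of $Y'$. So $X\cap U\preceq Y$.
\end{proof}

\begin{proposition}\label{comparison}
If $X$ is admissible, $Y$ is full and $\vol X<\vol Y$, then $X\preceq Y$.
\end{proposition}

\begin{proof}
Set aside disjoint full subsets $Y',Y''$ of $Y$ which are so small that the rest
of $Y$ still has volume greater than $\vol X$. There are $m$, $s$ and $\eta>0$
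such that $X$ is covered by $m$ cubes of side $s$, while the rest of $Y$ contains
$m$ disjoint closed cubes $Q_r$ of side $s+\eta$.

By Lemma~\ref{thin}, the part of $X$ near the hyperplanes $x_1\in\Q_\eta$ can be
moved into $Y'$. Partition the remainder into sets $X_1,\dots,X_m$, each
contained in a cube of side $s$. By Lemma~\ref{shear}, $X_r\sim X_r'$, where the
last coordinate of $X_r'$ lies in the last side of $Q_r$ and the other
coordinates are unchanged.

Choose $m$ disjoint full subsets of $Y''$. As $X_r'$ is admissible,
Lemma~\ref{thin} moves its part near the hyperplanes $x_d\in\Q_\eta$ into the
$r$-th of them. Lemma~\ref{shear} with $j=d$ moves the rest of $X_r'$ into $Q_r$.
\end{proof}

\paragraph{\it Third step}

The exchange argument in the next proof is Zylev's. We use two intermediate
copies, because the complements involved need not have a full intersection.
Disjoint unions are formed by translating sets far apart.

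\begin{proposition}\label{cancel}
Let $X$ and $Y$ be admissible and full. If $[X]=[Y]$ in $K_d(\cN)$, then
$X\sim Y$.
\end{proposition}

\begin{proof}
There are admissible sets $A_i$ and elements $\gamma_i\in\Gamma$ with
\[
1_X+\sum1_{A_i}=1_Y+\sum1_{\gamma_iA_i}.
\]
A common refinement shows that $X\sqcup R\sim Y\sqcup R$ for $R=\bigsqcup A_i$.
In particular, $X$ and $Y$ have the same volume $v$, and the same number of
points of each denominator.

We claim that $X\sqcup R\approx Y\sqcup R$ implies $X\approx Y$. Cutting $R$ into
small pieces and removing them one at a time, we may assume that $\vol R<v/3$.
Put $W=X\sqcup R$, and let $R'\subseteq W$ correspond to the copy of $R$ in
$Y\sqcup R$. Then $R'\approx R$ and $W\setminus R'\approx Y$. So $W\setminus R$
and $W\setminus R'$ are full and have volume $v$. By Lemma~\ref{split} they
contain small disjoint full subsets. We enlarge these to disjoint full sets
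$A\subseteq W\setminus R$ and $A'\subseteq W\setminus R'$ of volume greater than
$v/3$. Proposition~\ref{comparison} gives $S\subseteq A$ and $S'\subseteq A'$
with $S\approx R\approx S'$.

If two disjoint subsets of $W$ are related by $\approx$, then so are their
complements: exchange the two sets and fix everything else. Consecutive members
of the list $R,S,S',R'$ are disjoint. Therefore
\[
X=W\setminus R\approx W\setminus S\approx W\setminus S'\approx W\setminus R'
\approx Y,
\]
which proves the claim.

Thus $X\setminus F\sim Y\setminus F'$ for finite sets $F\subseteq X$ and
$F'\subseteq Y$ of rational points. By counting, $F$ and $F'$ have the same number
of points of each denominator. Lemma~\ref{orbits} gives $F\sim F'$, and hence
$X\sim Y$.
\end{proof}

For a $d$-dimensional rational polytope $P\subseteq\R^d$, let $\cN(P)$ be the set
of positive integers which are not the denominator of a point of $P$. It is
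finite by Lemma~\ref{split}. We can now state the classification.

\begin{theorem}\label{main}
Two $d$-dimensional rational polytopes $P,Q\subseteq\R^d$ are equidecomposable if
and only if $\cN(P)=\cN(Q)$ and $[P]=[Q]$ in the group $K_d(\cN(P))$ of
Corollary~\ref{symbols}.
\end{theorem}

\begin{proof}
An equidecomposition preserves denominators, and its pieces are admissible for
$\cN(P)$. So the conditions are necessary. Conversely, $P$ and $Q$ are the
closures of their interiors, so they are admissible and full for
$\cN=\cN(P)=\cN(Q)$. Apply Proposition~\ref{cancel}.
\end{proof}

If $P$ contains a lattice segment, then $\cN(P)=\varnothing$. For such polytopes
the invariant lies in $K_d$.

\section{Computing the invariant for lattice polytopes and pyramids}

Let $\Delta_k\in K_d$ be the class of an open unimodular $k$-simplex. The
following lemma is due to Betke and Kneser \cite{BK}. We include the short proof.

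\begin{lemma}\label{bk}
The class of a lattice polytope is an integer combination of
$\Delta_0,\dots,\Delta_d$.
\end{lemma}

\begin{proof}
It suffices to treat a lattice simplex $T$ with vertices $v_i$. We use induction,
first on the dimension and then on the normalised volume. If $T$ is not
unimodular, then $M_T$ contains a non-zero vector $\sum\lambda_i\tilde v_i$ with
$0\leq\lambda_i<1$. The sum $m=\sum\lambda_i$ is a positive integer, and more than
$m$ of the $\lambda_i$ are non-zero. Subtract $1$ from $m-1$ of these. We obtain
a lattice point $p$ whose barycentric coordinates satisfy $|\lambda_i|<1$.

Let $T_i$ arise from $T$ by replacing $v_i$ with $p$. The convex hull of $T$ and
$p$ is triangulated by the $T_i$ with $\lambda_i>0$. It is also triangulated by
$T$ together with the $T_i$ with $\lambda_i<0$. Since the volume of $T_i$ is
$|\lambda_i|$ times that of $T$, this expresses $[T]$ through lattice simplices
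of smaller volume or dimension.
\end{proof}

\begin{theorem}\label{lattice}
Two lattice polytopes in $\R^d$ are equidecomposable if and only if they have the
same Ehrhart polynomial.
\end{theorem}

\begin{proof}
Suppose that $L_P=L_Q$. Then $P$ and $Q$ have the same dimension, and we can move
both into a coordinate subspace of that dimension. Points and segments are
trivial, so we may assume that $P$ and $Q$ are $d$-dimensional with $d\geq2$.
Write $[P]=\sum f_k\Delta_k$. Then $L_P(n)=\sum f_k\binom{n-1}{k}$, so $L_P$
determines the $f_k$. Hence $[P]=[Q]$ in $K_d$, and Theorem~\ref{main} applies.
The converse is clear.
\end{proof}

For a polytope $P\subseteq\R^d$, put
\[
\Pyr P=\conv(P\times\{0\},e_{d+1})\subseteq\R^{d+1},\qquad
\Ehr_P(t)=1+\sum_{n\geq1}L_P(n)t^n .
\]
Then $\Ehr_{\Pyr P}=\Ehr_P/(1-t)$. To study pyramids, we assemble the relations
of Corollary~\ref{symbols} into the commutative graded ring
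\[
A=\Z[z,x_1,x_2,\dots]\big/\big(x_ax_b-x_{a+b}(x_a+x_b+z):a,b\geq1\big),
\]
whose generators have degree one. Put $w=x_1+z$. There is a ring homomorphism
$\epsilon\colon A\to\Q(t)$ with $\epsilon(z)=1$ and $\epsilon(x_a)=t^a/(1-t^a)$.

\begin{lemma}\label{torsion}
Every homogeneous element of $\ker\epsilon$ is annihilated by a power of $w$.
\end{lemma}

\begin{proof}
In $A[1/w]$, put $s=x_1/w$ and $q_a=1+s+\dots+s^{a-1}$. The relation
$x_{a+1}(x_a+w)=x_ax_1$ gives $q_ax_a=ws^a$ by induction on $a$. So $q_a$ divides
$s^a$. As $q_a\equiv1\bmod s$, it is invertible. Also $z=w(1-s)$. Hence every
element of degree $m$ has the form $w^mq(s)/\prod_iq_{a_i}$ with $q$ an integer
polynomial. Since $\epsilon$ sends $s$ to $t$, such an element lies in the kernel
only if $q=0$.
\end{proof}

\begin{theorem}\label{pyramid}
Let $P,Q\subseteq\R^d$ be $d$-dimensional rational polytopes.
\begin{itemize}
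\item[(i)] $L_P=L_Q$ if and only if $\Pyr^kP\sim\Pyr^kQ$ for all sufficiently
large $k$.
\item[(ii)] $L_P$ is a polynomial if and only if, for all sufficiently large $k$,
$\Pyr^kP$ is equidecomposable with a disjoint union of open unimodular simplices.
\end{itemize}
\end{theorem}

\begin{proof}
The ``if'' parts follow from the formula for $\Ehr_{\Pyr P}$. For the other
direction, choose a regular triangulation $\cT$ of $P$ and put
\[
\rho_P=\sum_{\sigma\in\cT}z^{d+1-|\sigma|}\prod_{v\in\sigma}x_{\den v}\in A_{d+1}.
\]
Here $|\sigma|$ is the number of vertices, and the empty simplex is included.
Then $\epsilon(\rho_P)=\Ehr_P$. Coning off $\cT$ gives $\rho_{\Pyr P}=w\rho_P$.

Define $\pi\colon A_m\to K_m$ as follows. By Lemma~\ref{orbits}, for $j\leq m$
there is exactly one orbit of regular simplices in $\R^m$ with ordered
denominators $(a_1,\dots,a_j,1)$. Send $x_{a_1}\cdots x_{a_j}z^{m-j}$ to the class
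of the union of this open simplex and its open facet opposite the last vertex.
Subdivision at an edge shows that $\pi$ respects the relations of $A$. By
construction,
\[
\pi(w^{k-1}\rho_P)=[\Pyr^kP]\qquad(k\geq1).
\]
For $k\geq2$, the polytope $\Pyr^kP$ contains a lattice segment, so it is full for
$\cN=\varnothing$.

(i) If $L_P=L_Q$, then $w^{k-1}(\rho_P-\rho_Q)=0$ for large $k$ by
Lemma~\ref{torsion}. Apply $\pi$ and Proposition~\ref{cancel}.

(ii) Write $L_P(n)=\sum f_j\binom{n-1}{j}$ with $f_j\in\Z$, and put
$f(x)=1+\sum f_jx^{j+1}$. Then $\Ehr_P(t)=f(t/(1-t))$, so $f$ is positive on
$[0,\infty)$, and it has degree $d+1$. By P\'olya's theorem \cite[\S~2.24]{HLP},
for large $k$ all coefficients of
\[
(1+x)^kf(x)=1+\sum_{j=0}^{d+k}n_jx^{j+1}
\]
are positive. Let $Y\subseteq\R^{d+k}$ be a disjoint union of open unimodular
simplices, $n_j$ of them of dimension $j$. It is full. The homogenisation
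$\tilde f(x_1,z)\in A_{d+1}$ satisfies $\epsilon(\tilde f)=\epsilon(\rho_P)$ and
$\pi(w^{k-1}\tilde f)=[Y]$. As in (i), we get $\Pyr^kP\sim Y$ for large $k$.
\end{proof}

\section{Examples}\label{examples}

We now show that the pyramids in Theorem~\ref{pyramid}(ii) cannot be omitted. For
this we need to control the poles of Ehrhart series.

Let $C$ be a rational polytope whose non-lattice vertices are the vertices of a
face $F$ of dimension at most one. Let $N$ be the denominator of the affine hull
of $F$. Write $C/F$ for the image of the cone over $C$ in the space spanned by the
lattice $\Z^{d+1}/M_F$. On this lattice, $h$ is defined modulo $N$. The lattice
points of $C/F$ have a rational generating function. For a root of unity
$\xi\neq1$, let $\kappa_C(\xi)$ be its value at the character $\xi^h$ if
$\xi^N=1$, and put $\kappa_C(\xi)=0$ otherwise.

\begin{lemma}\label{poles}
At $t=\xi$, the function $\Ehr_C-\kappa_C(\xi)\Ehr_F$ has a pole of order at most
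$\dim F$.
\end{lemma}

\begin{proof}
Triangulate $C$ without new vertices. Simplices which do not contain $F$
contribute poles of order at most $\dim F$. By inclusion and exclusion we may
therefore assume that $C$ is a simplex. Then
\[
\Ehr_C(t)=\sum_{m\in\Pi}t^{h(m)}\Big/\prod_v(1-t^{\den v}),
\]
where $\Pi$ is the set of lattice points in the half-open parallelepiped spanned
by the $\tilde v$. If $\xi^{\den v}\neq1$ for a vertex $v$ of $F$, there is nothing
to prove.

Otherwise $\xi^h$ is a character of the finite group
$G=M_F/\sum_{v\in F}\Z\tilde v$. The set $\Pi$ maps onto the corresponding set
$\bar\Pi$ for $C/F$, and the fibres are cosets of $G$. So the numerator at $\xi$ is
$|G|\sum_{m\in\bar\Pi}\xi^{h(m)}$ if $\xi^N=1$, and it is zero otherwise.
Comparison with the same formula for $F$ proves the lemma.
\end{proof}

Put $y_a=(1-\xi^a)^{-1}$. Suppose that $C/F$ is two-dimensional and is subdivided
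by vectors $u_0,\dots,u_k$, any two consecutive ones forming a basis. If their
heights $a_j$ are prime to $N$ and $\xi^N=1$, then
\begin{equation}\label{chain}
\kappa_C(\xi)=\sum_{j=1}^ky_{a_{j-1}}y_{a_j}-\sum_{j=1}^{k-1}y_{a_j}.
\end{equation}

\subsection{A triangle and a modular symbol}

\begin{proposition}\label{triangle}
The triangle $T$ with vertices $(-1,0)$, $(1/11,0)$ and $(621,2090)$ has Ehrhart
function $1140n^2+2n+1$. So does the lattice triangle with vertices $(0,0)$,
$(2,0)$ and $(1,1140)$. But $T$ is not equidecomposable, by rational pieces, with
any disjoint union of open lattice simplices.
\end{proposition}

\begin{proof}
Let $v=(1/11,0)$. We identify $\Z^3/M_v$ with $\Z^2$ by
$(p,q,h)\mapsto(11p-h,q)$. The height is then minus the first coordinate,
modulo $11$. The cone $T/v$ is subdivided into regular cones by
\[
(-1,0),\quad(3,1),\quad(13,4),\quad(49,15),\quad(183,56),\quad(683,209).
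\]
These vectors have heights $a_j=8^j\bmod11$ for $0\leq j\leq5$. For
$\xi=e^{2\pi i/11}$ we have $y_a=\frac12(1+ic_a)$ with $c_a=\cot(\pi a/11)$. So
\eqref{chain} gives
\[
4\kappa_T(\xi)=-3-\sum_{j=1}^5c_{a_{j-1}}c_{a_j}+i(c_{a_0}+c_{a_5}).
\]
Here $a_5=-a_0$, and $a_0,\dots,a_4$ represent the non-zero residues up to sign.
Thus the sum equals $\frac12\sum_{a=1}^{10}c_ac_{8a}=22\,s(8,11)=-3$, where $s$
denotes the Dedekind sum. Hence $\kappa_T$ vanishes at $\xi$ and at its
conjugates. By Lemma~\ref{poles}, $L_T$ is a polynomial. Pick's formula, applied
to $11T$ and to the lattice triangle, gives the stated value.

Define $f\colon\Z/11\to\Z$ by $f(3)=f(4)=1$, $f(7)=f(8)=-1$, and $f=0$ elsewhere.
Put $\psi(a,b)=f(b/a)$ if $11\nmid ab$, and $\psi(a,b)=0$ otherwise. Checking the
residues one by one, we find
\begin{gather*}
\psi(a,b)=\psi(b,a)=-\psi(-a,b),\\
\psi(a,b)=\psi(a,a+b)+\psi(a+b,b).
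\end{gather*}
These are Manin's relations for modular symbols \cite{Ma}. Let $\delta$ vanish on
symbols with at most two entries. Let $\delta\sym{a,b,c}$ be the sum, over the
entries equal to $11$, of $\psi$ evaluated at the other two entries. The
relations of Corollary~\ref{symbols} are respected. Indeed, an entry $c=11$ is
handled by the three-term relation, an entry $a=11$ or $b=11$ by periodicity,
and an entry $a+b=11$ by oddness. So $\delta$ is a homomorphism $K_2\to\Z$. It
vanishes on lattice simplices by Lemma~\ref{bk}.

In a regular triangulation of $T$, each point of denominator $11$ contributes a
sum of values of $\psi$ over a regular subdivision of its tangent cone. By (T2)
and the three-term relation, this sum depends only on the cone. By oddness it
vanishes for a plane or a half-plane. So only $v$ contributes, and
$\delta[T]=5f(8)=-5$.
\end{proof}

\subsection{An obstruction for arbitrary pieces}

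The homomorphism $\delta$ is defined only for rational pieces. In dimension
three we can use an invariant of Hadwiger's type \cite{Ha}, which makes sense for
all polytopes. Let $\chi$ be the non-trivial character modulo $3$. Consider flags
$v\in\ell\subseteq H$ in $\R^3$, consisting of a point, a line and a plane with
denominators $9$, $3$ and $1$.

Each side of $\ell$ in $H$ determines a generator of $M_H/M_\ell$. If its height
is $b\bmod3$, we give that side the sign $\chi(b)$. Each side of $v$ in $\ell$
determines a generator of $M_\ell/M_v$. If its height is $3a\bmod9$, we give that
side the sign $\chi(a)$. In both cases opposite sides have opposite signs.

Let $f$ be an integer combination of characteristic functions of real polytopes.
For a plane $H$ of denominator $1$, form the function $2f-f_+-f_-$ on $H$, where
$f_\pm$ are the limits from the two sides. It is defined almost everywhere, and
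it vanishes for all but finitely many $H$. For each line $\ell\subseteq H$ of
denominator $3$, take the signed sum of its limits from the two sides of $\ell$.
This is a step function on $\ell$, which vanishes for all but finitely many
$\ell$. For each $v\in\ell$ of denominator $9$, take again the signed sum of the
two limits. Let $\Theta(f)$ be the sum of the resulting integers over all flags.

The functional $\Theta$ is additive and $\Gamma$-invariant. It vanishes on lattice
polytopes, because their edges lie on lines of denominator $1$. For a
three-dimensional polytope, it is the sum, over the flags of faces with
denominators $9,3,1$, of the product of the signs of the two inner sides.

We build our polytope from local pieces. Call a three-dimensional rational
polytope a \emph{cap} if the outer normals of those facets which contain a
non-lattice vertex span a pointed cone.

\begin{lemma}\label{glue}
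Given caps $C_1,\dots,C_m$, there is a three-dimensional rational polytope $P$
such that $L_P-\sum L_{C_j}$ is a polynomial and $\Theta(P)=\sum\Theta(C_j)$.
\end{lemma}

\begin{proof}
Let $p_1,\dots,p_m$ be distinct vertices of a lattice polytope. Apply
Lemma~\ref{cones} in the dual space. After moving $C_j$ by an element of
$GL_3(\Z)$, the normals in the definition of a cap lie in the interior of the
normal cone at $p_j$. Translate $C_j$ by $Rp_j$ for a large integer $R$. Then all
the other caps satisfy the facet inequalities of $C_j$ at its non-lattice
vertices.

Let $P$ be the convex hull of the translated caps. Its non-lattice vertices are
exactly those of the caps, with the same tangent cones. This gives the claim on
$\Theta$. Brion's formula \cite{Br} writes the lattice point generating function
of $nP$ as the sum of those of its vertex cones. Taking constant terms along a
generic line through the identity of the torus, we express $L_P(n)$ as a sum over
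the vertices, in which a lattice vertex contributes a polynomial in $n$. Do the
same for the caps, with the same line, and subtract.
\end{proof}

\begin{lemma}\label{correct}
Let $g\colon\Z/9\to\Q$. There are an integer $m\geq1$ and finitely many caps $C_j$
with $\Theta(C_j)=0$ such that $mg+\sum L_{C_j}$ is a polynomial.
\end{lemma}

\begin{proof}
We use tetrahedra with three lattice vertices and one vertex $v$ of denominator
$N\in\{3,9\}$. They are caps, and $\Theta$ vanishes on them since every edge
contains a lattice point. Every simplicial cone in $\Z^4/M_v$ whose three
generators have heights prime to $N$ comes from such a tetrahedron, because each
of its edges then contains a lattice point. Also, every triple of units modulo
$N$ is the triple of heights of a basis of $\Z^4/M_v$.

Let $a,b$ be units modulo $N$. A basis with heights $a,-a,b$ gives
$\kappa=y_ay_{-a}y_b$. Next take a basis $u,u',u''$ with heights $a,a,b$, and the
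cone spanned by $u$, $u+k(u'-u)$ and $u''$. By \eqref{chain} and
$y_a+y_{-a}=1$, it gives
\[
\kappa=(y_a-ky_ay_{-a})y_b .
\]
Letting $k\to\infty$, we see that the closed convex cone generated by the values
$\kappa(\xi)$ in $\Q(\xi)\otimes\R$ contains all the elements $\pm y_ay_{-a}y_b$.

For a primitive $N$-th root of unity $\xi$, these elements span $\Q(\xi)$. Indeed,
$y_1$ and $y_{-1}$ form a basis over the real subfield. For $N=3$ this subfield is
$\Q$. For $N=9$ it is cyclic cubic, and the three conjugates $y_ay_{-a}$ form a
basis of it, since they are distinct and have positive sum.

The Fourier coefficients at a primitive cube root $\omega$ and a primitive ninth
root $\zeta$ identify the functions $\Z/9\to\Q$ modulo constants with
$V=\Q(\omega)\oplus\Q(\zeta)$. By Lemma~\ref{poles}, the non-polynomial part of
$L_C$ is $(\kappa_C(\omega)/3,\,0)$ for $N=3$, and
$(\kappa_C(\omega)/9,\,\kappa_C(\zeta)/9)$ for $N=9$. A real linear form which is
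non-negative on all these vectors therefore vanishes on the first summand, and
then on the second. So they generate $V\otimes\R$ as a convex cone. In
particular, $-g$ is a non-negative rational combination of them. Now clear
denominators.
\end{proof}

\begin{theorem}\label{counter}
There is a three-dimensional rational polytope whose Ehrhart function is a
polynomial, and which is not equidecomposable with any disjoint union of open
lattice simplices, even if pieces with arbitrary real vertices are allowed.
\end{theorem}

\begin{proof}
The line $\ell=\{(1/3,0,z):z\in\R\}$ has denominator $3$. Let $F_1$ and $F_2$ be
its segments $0\leq z\leq1/9$ and $1/9\leq z\leq2/9$. In $\Z^4/M_\ell$, choose two
cones. The first is spanned by a basis with heights $2,2$. The second is spanned
by $u$ and $2u'-u$, where $u,u'$ is a basis with heights $1,1$.

Each cone corresponds to a wedge with edge $\ell$, and both sides of the wedge
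contain lattice points. In the $i$-th wedge choose a lattice point $p_i$ on one
side and $q_i$ on the other. For a large integer $R$, put
\[
C_i=\conv(F_i,\ p_i\pm Re_3,\ q_i\pm Re_3).
\]
This is a roof with ridge $F_i$ over a lattice parallelogram. The direction from
the ridge to the centre of the base points inwards at all four sloping facets.
So $C_i$ is a cap.

Let $\omega$ be a primitive cube root of unity and $y=(1-\omega)^{-1}$, so that
$y(1-y)=1/3$. By \eqref{chain},
\[
\kappa_{C_1}(\omega)=(1-y)^2=\tfrac23-y,\qquad
\kappa_{C_2}(\omega)=2y^2-y=y-\tfrac23 .
\]
The segments $F_1$ and $F_2$ have equal length, so their Ehrhart series have the
same leading term at $\omega$. By Lemma~\ref{poles}, all poles of
$\Ehr_{C_1}+\Ehr_{C_2}$ other than $1$ are simple. Thus $L_{C_1}+L_{C_2}$ is the
sum of a polynomial and a function of period $9$.

Only the ridges contribute to $\Theta$. The signs of the two facets along the
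ridge add up to $-2$ for $C_1$ and to $2$ for $C_2$. The segment $F_1$ is regular
with denominators $3,9$, so its end of denominator $9$ has sign $\chi(1)=1$. The
midpoint of $F_2$ cuts it into two regular segments with denominators $9,6$, so
both its ends have sign $\chi(2)=-1$. Hence
\[
\Theta(C_1)+\Theta(C_2)=(-2)\cdot1+2\cdot(-2)=-6 .
\]
By Lemma~\ref{correct}, we can add caps with $\Theta=0$ to $m$ copies of $C_1$ and
$C_2$, for some $m\geq1$, so that the sum of all the Ehrhart functions is a
polynomial. Lemma~\ref{glue} gives a polytope $P$ such that $L_P$ is a polynomial
and $\Theta(P)=-6m\neq0$. But $\Theta$ vanishes on every set which is
equidecomposable with a disjoint union of open lattice simplices.
\end{proof}

\begin{question}
Several problems remain. What is the structure of $K_d(\cN)$, and is equality in
this group decidable? Is the map $K_d(\cN)\to K_d$ injective? Can the denominators
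of the pieces in Theorem~\ref{lattice} be bounded in terms of $d$ alone? Does the
conjecture of Haase and McAllister hold for polygons if irrational pieces are
allowed?
\end{question}

\end{document}
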